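\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\M}{\mathfrak M}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\Reg}{\mathcal R}
\newcommand{\Tri}{\mathcal T}
\newcommand{\Sing}{\mathcal S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The $120^\circ$ law in fractional segregation]{Plateau's $120^\circ$ law for segregated configurations of the fractional Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R35, 35R11, 35J70, 35B44, 35B53}
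\keywords{Segregation, fractional Laplacian, triple junctions, stable cones}

\begin{abstract}
We determine the codimension two singularities of minimal segregated configurations for $(-\Delta)^s$ in $\R^n$, for every $s\in(0,1)$ and any number of components. Outside a closed set of dimension at most $n-3$, the free boundary consists of $C^{1,\alpha}$ hypersurfaces which meet in threes, at $120^\circ$, along $C^{1,\alpha}$ submanifolds. The bound $n-3$ is sharp. With two components the whole singular set has dimension at most $n-3$, and is empty in the plane. These statements are false for the ordinary Laplacian. The main step is to prove that every planar junction of four or more interfaces is unstable.
\end{abstract}
\maketitle

\section{Introduction}

Densities which diffuse and strongly repel each other end up occupying disjoint regions. With fractional diffusion of order $s\in(0,1)$, the basic model is the Gross--Pitaevskii type system
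\[
(-\Delta)^su_i=-\Lambda\,u_i\sum_{j\ne i}u_j^2,\qquad i=1,\dots,k .
\]
The limit $\Lambda\to\infty$, studied in \cite{TVZ,TVZ2}, leads to the minimization of
\begin{equation}\label{nonlocal}
\sum_{i=1}^k\iint\frac{|u_i(x)-u_i(\xi)|^2}{|x-\xi|^{n+2s}}\,dx\,d\xi,\qquad u_i\ge0,\quad u_iu_j=0\ \ (i\ne j),
\end{equation}
with prescribed exterior data. This paper describes how the phases of a minimizer can meet.

For the ordinary Laplacian, the interface is smooth outside a set of dimension at most $n-2$ \cite{GS,CTV,CL,TT}. Junctions of all orders occur: for every $\ell\ge3$, the restrictions of $|\mathrm{Re}(x_1+ix_2)^{\ell/2}|$ to its $\ell$ nodal sectors form a minimizer, and for even $\ell$ two components suffice. The regularity of the interface near junctions with $\ell=3$ was proved by Ognibene and Velichkov \cite{OV}.

We treat the fractional problem through the extension of \cite{CS}. Write $X=(x,y)\in\R^n\times\R$, identify $\R^n$ with $\{y=0\}$, and set $L=\mathrm{div}(|y|^{1-2s}\nabla\,\cdot)$. All functions of $X$ are even in $y$. Integrals and function spaces on $\R^{n+1}$ and on its spheres carry the weight $|y|^{1-2s}$.

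\begin{defn}[Minimal segregated configurations]
Let $B\subset\R^{n+1}$ be a ball centered on $\R^n$. A map $u\in H^1(B;\R^k)$ is \emph{segregated} if $u_i\geq0$ and $u_iu_j=0$ on $B\cap\R^n$ for $i\ne j$. We write $u\in\M(B)$ if, moreover, $u$ minimizes $\int_B|\nabla u|^2$ among segregated maps which agree with it outside a compact subset of $B$. Such maps are continuous (Proposition \ref{compact}). The \emph{nodal set} is $\N(u)=\{x: u(x,0)=0\}$.
\end{defn}

Extensions of minimizers of \eqref{nonlocal} belong to this class. The optimal regularity of the densities was studied in \cite{TVZ} for $s=1/2$, and by Tortone and Zilio \cite{TZ} for general $s$. Our starting point is the following theorem of De Silva and Terracini.

\begin{thm}[Partial regularity, \cite{DT}]\label{DTthm}
Let $s=1/2$ and $0\not\equiv u\in\M(B)$. Then $\N(u)$ is a $C^{1,\alpha}$ hypersurface outside a relatively closed set of Hausdorff dimension at most $n-2$.
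\end{thm}

This matches the theory for $s=1$, but gives no description of the singular points. We show that at those points the two theories differ. Fractional interfaces obey the law which Taylor \cite{Ta} proved for the edges of soap films.

\begin{thm}[Structure of the nodal set]\label{main}
Let $s\in(0,1)$, $n\ge2$, $k\ge2$ and $0\not\equiv u\in\M(B)$. Then $\N(u)$ is a disjoint union $\Reg\cup\Tri\cup\Sing$ with the following properties, for some $\alpha>0$.
\begin{enumerate}
\item Near each point of $\Reg$, the set $\N(u)$ is a $C^{1,\alpha}$ hypersurface separating two different components.
\item $\Tri$ is an $(n-2)$-dimensional $C^{1,\alpha}$ submanifold. Near each of its points, $\N(u)$ consists of three hypersurfaces which are $C^{1,\alpha}$ up to their common boundary $\Tri$, meet there at $120^\circ$, and separate three different components.
\item $\Sing$ is relatively closed and has Hausdorff dimension at most $n-3$. It is empty if $n=2$ and locally finite if $n=3$.
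\end{enumerate}
In particular, $\Tri=\emptyset$ if $k=2$. For every $s$, there are minimizers with $\Tri\ne\emptyset$ if $k\ge3$, and minimizers for which $\Sing$ is nonempty of dimension $n-3$ if $k\ge4$ and $n\ge3$.
\end{thm}

Two homogeneous configurations are involved. The \emph{flat cone} is
\[
U=(U_+,U_-),\qquad U_\pm=\Big(\frac{\rho\pm x_n}{2}\Big)^s,\qquad \rho=\sqrt{x_n^2+y^2}.
\]
Next, let $\Sigma\subset\R^2$ be an open sector of angle $\omega$. Up to a factor, there is exactly one homogeneous function of positive degree on $\R^3$ which vanishes on $\R^2\setminus\Sigma$ and is positive and $L$-harmonic elsewhere. It comes from the first eigenfunction of a slit sphere. Its degree $\gamma(\omega)$ is strictly decreasing, with $\gamma(\pi)=s$ and $\gamma(\omega)<2s$. The \emph{triple cone} $Y=(Y_1,Y_2,Y_3)$ consists of this function for $\omega=2\pi/3$ and its rotations by $\pm2\pi/3$, extended as constants in $x_3,\dots,x_n$.

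We call \emph{models} the maps obtained from $U$ and $Y$ by rigid motions of $\R^n$, multiplication by a positive constant, addition of zero components and relabeling. Theorem \ref{main} follows from the next two results.

\begin{thm}[Classification of planar cones]\label{class}
If $n=2$, every nonzero homogeneous minimizer of positive degree is a model.
\end{thm}

\begin{thm}[Local regularity]\label{epsreg}
There are $\bar\eps,\bar r>0$, depending on $n,s,k$, with the following property. Let $P$ be $U$ or $Y$, completed by zero components, and let $u\in\M(B_1)$ satisfy $\|u-P\|_{L^2(B_1)}\le\bar\eps$. Then, in $B_{\bar r}$, the additional components of $u$ have zero trace, and the tangent cone at every nodal point is unique and is a model. Moreover, $\N(u)$ is there a $C^{1,\alpha}$ graph if $P=U$, and has the form described in Theorem \ref{main}(2) if $P=Y$.
\end{thm}

\begin{rem}
(a) Minimality cannot be weakened to stationarity. By symmetry, $\ell$ equal sectors carrying $\ell$ components form a stationary cone for every $\ell$.

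(b) Theorem \ref{class} is proved by a second variation argument, as in \cite{CJK} for the one-phase problem. The use of $s$-harmonic functions which blow up at the free boundary to express stability is due to Fern\'andez-Real and Ros-Oton \cite{FR}. The difficulty here is that the cones are not explicit, and that one component may occupy several sectors of unknown angles. We reduce the problem to estimates on a single sector, in which only its angle appears.

(c) Related results for other functionals are the instability of the cross in the unstable obstacle problem \cite{MW}, the flatness of planar nonlocal minimal cones \cite{SV}, and the $120^\circ$ law for planar fractional perimeter clusters of order close to one \cite{CN}.

(d) For $s=1/2$, the flat case of Theorem \ref{epsreg} goes back to \cite{DT}. Our proof combines a viscosity linearization, in the spirit of \cite{DR,DT}, with Simon's approach to triple junctions \cite{S1}; see also \cite{OV}. We do not treat reaction terms, and we do not classify the tangent cones at points of $\Sing$.
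\end{rem}

Section \ref{sec2} sets up the blow-up analysis. Section \ref{sec3} derives the stability inequality, and Section \ref{sec4} uses it to prove Theorem \ref{class}. In Section \ref{sec5} we linearize around the models, and in Section \ref{sec6} we prove Theorem \ref{epsreg}. Section \ref{sec7} contains the proof of Theorem \ref{main}. Two auxiliary lemmas are in the Appendix.

\section{Minimal configurations and their blow-ups}\label{sec2}

We use freely the Harnack inequality and the local estimates for $L$ from \cite{FKS,CS}. Let $0\not\equiv u\in\M(B)$. Each $u_i$ is $L$-harmonic in $\{y\ne0\}$. Comparison with $(u_i-t\eta)^+$, $\eta\geq0$, shows that it is $L$-subharmonic in $B$.

For $x\in\R^n$, let $H(x,r)$ be the mean of $|u|^2$ over $\p B_r(x)$, and let
\[
N(x,r)=r\int_{B_r(x)}|\nabla u|^2\Big/\int_{\p B_r(x)}|u|^2,\qquad \gamma_u(x)=N(x,0^+).
\]
Radial domain variations and the variations $(1+t\eta)u$ are admissible. They give Almgren's formula in the usual way \cite{DT,TZ}: $N$ is nondecreasing in $r$, it is constant only if $u$ is homogeneous about $x$, and $r\p_r\log H=2N$.

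\begin{prop}[Compactness]\label{compact}
A sequence in $\M(B_1)$ which is bounded in $L^2$ is locally bounded in a H\"older space. A subsequence converges locally uniformly and in $H^1_{\rm loc}$ to a map which is minimal in every smaller ball.
\end{prop}

\begin{proof}
We claim that there is $\eps_0>0$ such that, if $H(0,1)=1$ and $N(0,1)\le\eps_0$, then one component is at least $1/4$ in $B_{1/2}$. For small $\eps_0$, the map $u$ is $H^1$-close to a constant segregated unit vector, say $(1,0,\dots,0)$. By subharmonicity, $u_i\le\delta$ in $B_{3/4}$ for $i\ge2$, with $\delta$ small.

Let $t\in[\frac14,\frac12]$ and $w=(t-u_1)^+$. Let $\eta$ be a cutoff between $B_r$ and $B_R$, where $r<R\le3/4$. The competitor
\[
\tilde u_1=u_1+(2\eta-1)^+w,\qquad \tilde u_i=\min\{u_i,\delta(1-2\eta w/t)^+\}\quad(i\geq2)
\]
is segregated, and gives
\[
\int_{B_r}|\nabla w|^2\le C\int_{B_R\setminus B_r}|\nabla w|^2+C\delta^2\int_{B_r}|\nabla w|^2+\frac{C}{(R-r)^2}\int_{B_R}w^2 .
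\]
Hole filling turns this into a Caccioppoli inequality. Since $w$ is small in $L^2$, De Giorgi's iteration proves the claim.

Thus, about any $x\in\R^n$, the function $H$ decays at least like $r^{2\eps_0}$ as long as $N>\eps_0$. Once $N\le\eps_0$, one component is $L$-harmonic in $B_{r/2}(x)$ and the others have zero trace there. The H\"older estimate follows. In particular, $u_i$ is $L$-harmonic where it is positive.

The identity $\int|\nabla u|^2\eta=-\sum_i\int u_i\nabla u_i\cdot\nabla\eta$ upgrades uniform convergence $u^j\to u$ to $H^1_{\rm loc}$ convergence. Finally, let $v$ be a competitor for $u$, and let $\eta$ be a cutoff equal to $1$ on $\{v\ne u\}$. Then $(v_i+u^j_i-u_i-\eta|u_i^j-u_i|)^+$ is a competitor for $u^j$ which converges to $v$ in $H^1_{\rm loc}$. So $u$ is minimal.
\end{proof}

The usual consequences follow. The frequency $\gamma_u(x)$ is upper semicontinuous in $(u,x)$. At a nodal point, the rescalings $u(x+r\,\cdot)/\sqrt{H(x,r)}$ subconverge to \emph{tangent cones}. These are \emph{minimal cones}, by which we mean nonzero homogeneous minimizers of positive degree, and their degree is $\gamma_u(x)$. For a minimal cone $u$ of degree $\gamma$ we have $\gamma_u\le\gamma$. The set $\{\gamma_u=\gamma\}$ is the \emph{spine}, the subspace along which $u$ is invariant. A tangent cone to $u$ at a nodal point $x\ne0$ is invariant along $x$.

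A cylinder is minimal if and only if its cross section is. One implication is Fubini's theorem. For the other, use a competitor $v$ for the cross section $u$ on a long segment, and return to $u$ at bounded cost by interpolating linearly from $v$ to $\min(u,v)$ and then to $u$.

\begin{lem}\label{cones}
Let $u$ be a minimal cone of degree $\gamma$, with $n\ge1$.
\begin{enumerate}
\item At least two components have nonzero trace, $\gamma<2s$, and each component is the Poisson extension of its trace.
\item $\gamma\ge s$, with equality only for flat models. If $n=1$, then $u$ is flat.
\item If $n=2$, then $\N(u)$ is a finite union of rays, and the tangent cones along them are flat.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If at most one trace is nonzero, some nonzero component is an unconstrained minimizer. It is then $L$-harmonic, nonnegative and zero at the origin, which is impossible.

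A component with nonzero trace is a first eigenfunction on the sphere, with Dirichlet condition on a proper closed subset of the equator. The whole equator corresponds to $|y|^{2s}$. Hence $\gamma<2s$, and a homogeneous solution of degree $\gamma$ with zero trace vanishes.

(2) If $n=1$, then by (1) the nonzero components are $a_+U_+$ and $a_-U_-$. Domain variations in the direction $e_n$ give
\[
0=\sum_\pm a_\pm^2\int_{\p B_1}\big(2\p_nU_\pm\p_\rho U_\pm-x_n|\nabla U_\pm|^2\big)=(a_+^2-a_-^2)\int_{\p B_1}|\nabla U_+|^2 ,
\]
so $u$ is flat. If $n\ge2$, the unit sphere of $\R^n$ is connected, so it contains a nodal point. Blowing up there gives $\gamma\ge s$ by induction. If $\gamma=s$, it follows that $\N(u)$ is the spine. Since $\N(u)$ disconnects $\R^n$, it is a hyperplane.

(3) Tangent cones away from the origin are cylinders over one-dimensional cones, hence flat. If nodal rays accumulated at a ray, rescaling by their distance to it would give a flat cone with two nodal lines.
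\end{proof}

\section{The stability inequality}\label{sec3}

In this section and the next, $n=2$ and we work with traces, in polar coordinates $r=e^\tau$, $\theta$.

\subsection{Operators on the circle} For $|z|<1+s$, define $A_z$ by
\[
(-\Delta)^s\big(r^{s-1+z}v(\theta)\big)=r^{-s-1+z}A_zv(\theta).
\]
Off the diagonal, $A_z$ has kernel $-K_z(\theta-\theta')$, where
\[
K_z(\theta)=\int_\R\cosh(z\tau)\,\mathsf k(\tau,\theta)\,d\tau,\qquad \mathsf k(\tau,\theta)=\frac{c_s}{(2\cosh\tau-2\cos\theta)^{1+s}},
\]
and $c_s$ is the constant in the definition of $(-\Delta)^s$. For $0\le z'<z$,
\begin{equation}\label{diff}
A_{z'}v-A_zv=(K_z-K_{z'})*v .
\end{equation}
The kernel $K_z-K_{z'}$ is integrable. Like $K_z$, it is positive, even, and decreasing on $(0,\pi)$.

By the formula for the Fourier transform of a homogeneous function, $A_z$ multiplies $e^{i\nu\theta}$ by
\begin{equation}\label{symbol}
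A_z(\nu)=4^s\prod_\pm\frac{\Gamma\big(\frac{|\nu|+1+s\pm z}2\big)}{\Gamma\big(\frac{|\nu|+1-s\pm z}2\big)}\sim|\nu|^{2s}\big(1+c_1(z)\nu^{-2}+c_2(z)\nu^{-4}+\cdots\big).
\end{equation}
So $A_z=A_{-z}$ is a classical elliptic pseudodifferential operator of order $2s$ with even symbol.

Let $\Omega$ be a finite union of open arcs with disjoint closures. Let $d$ be smooth and positive in $\Omega$, and equal to the distance to $\p\Omega$ near $\p\Omega$. Let $\E_\sigma(\Omega)=d^\sigma C^\infty(\overline\Omega)$, extended by zero. For $v\in\E_{s-1}$ and $p\in\p\Omega$, write
\[
v=f_p(v)\,d^{s-1}+g_p(v)\,d^s+O(d^{s+1})\quad\text{near }p .
\]
Let $\la v,w\ra$ be the $L^2(\mathbb S^1)$ pairing divided by $\Gamma(s)\Gamma(1+s)$, and let $[v,w]_z=\la v,(A_zw)|_\Omega\ra$. We use three results of Grubb \cite{G1,G2} on operators of this type.
\begin{itemize}
\item If $v\in\E_{s-1}$, then $(A_zv)|_\Omega\in C^\infty(\overline\Omega)$.
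\item If $v\in H^s$ is supported in $\overline\Omega$ and $(A_zv)|_\Omega\in C^\infty(\overline\Omega)$, then $v\in\E_s$.
\item For $v,w\in\E_{s-1}$, Green's formula holds:
\end{itemize}
\begin{equation}\label{green}
[v,w]_z-[w,v]_z=\sum_{p\in\p\Omega}\big(f_p(v)g_p(w)-g_p(v)f_p(w)\big).
\end{equation}
The general formula \cite[Theorem 4.4]{G2} has one more term, bilinear in $f(v)$ and $f(w)$. It vanishes here, as one sees by taking $v=w$, and then $v,w$ supported near different endpoints. We set
\[
q_z(v)=[v,v]_z-\sum_{p\in\p\Omega}f_p(v)g_p(v).
\]

\subsection{The second variation} Let $u$ be a planar minimal cone of degree $\gamma$, with traces $r^\gamma\varphi_i(\theta)$. Put $\Omega_i=\{\varphi_i>0\}$ and $z=1-s+\gamma\in[1,1+s)$. By Lemma \ref{cones}, the circle is divided into finitely many arcs, and adjacent arcs belong to different sets $\Omega_i$.

Since $A_z\varphi_i=0$ in $\Omega_i$, we have $\varphi_i\in\E_s(\Omega_i)$. Near $p\in\p\Omega_i$, write
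\begin{equation}\label{beta}
\varphi_i=a_pd^s+b_{i,p}d^{s+1}+\cdots,\qquad \beta_{i,p}=\frac{(1+s)b_{i,p}}{s\,a_p}=\frac{g_p(\varphi_i')}{f_p(\varphi_i')} .
\end{equation}
The tangent cone at $p$ is flat, so $a_p$ is positive and is the same on both sides of $p$.

\begin{prop}[Stability inequality]\label{stab}
Let $v_i\in\E_{s-1}(\Omega_i)$, with $f_p(v_i)=-f_p(v_j)$ whenever $p\in\p\Omega_i\cap\p\Omega_j$ and $i\ne j$. Then
\[
Q(v):=\sum_i\Big(q_0(v_i)+\sum_{p\in\p\Omega_i}\beta_{i,p}f_p(v_i)^2\Big)\ge0 .
\]
\end{prop}

\begin{proof}
Sums over $i$ are understood.

\emph{Step 1: varying the angles.} Let $\{\chi_p\}$ be a smooth partition of unity on the circle, indexed by the endpoints, with $\chi_p=1$ near $p$. Put $\psi^p=(\chi_p\varphi)'$. By the assumption on $v$, there are numbers $c_p$ such that $v=\psi+w$, with $\psi=\sum c_p\psi^p$ and $w_i\in\E_s(\Omega_i)$. For small $t$,
\[
\varphi^t(\theta)=\sum_p\big(\chi_p(\varphi+tw)\big)(\theta+tc_p)
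\]
is nonnegative and segregated. The curve $t\mapsto\varphi^t$ is $C^1$ in $H^{s-1}$, with derivative $v$ at $t=0$.

Expand $\la\varphi^t,A_z\varphi^t\ra$ as a double sum over $p,p'$. The terms with $p=p'$ are unaffected by the translations. In the others the singular supports are disjoint. Hence the sum is smooth in $t$. It vanishes at $t=0$, and the coefficient of $t^2$ is
\[
[w,w]_z-\sum_{p,p'}\Big(\tfrac12(c_p-c_{p'})^2[\psi^p,\psi^{p'}]_z+2(c_p-c_{p'})[\chi_pw,\psi^{p'}]_z\Big).
\]
The matrix $[\psi^p,\psi^{p'}]_z$ is symmetric, and $\sum_{p'}A_z\psi_i^{p'}=A_z\varphi_i'=0$ in $\Omega_i$. So this coefficient equals
\[
[w,w]_z+2[w,\psi]_z+[\psi,\psi]_z=[v,v]_z-\sum_pf_p(v)g_p(w)=q_z(v)+\sum_p\beta_pf_p(v)^2 .
\]
Here we used \eqref{green} and $g_p(\psi)=\beta_pf_p(v)$.

\emph{Step 2: localizing in $r$.} For $\xi\in C_c^\infty(\R)$, take the competitor with trace $r^\gamma\varphi^{t(\tau)}$, where $t(\tau)=\eps e^{-z\tau}\xi(\tau)$. It differs from the trace of $u$ by $r^{s-1}G$, where $G=e^{z\tau}(\varphi^{t(\tau)}-\varphi)$. Add to $u$ the Poisson extension of this difference, cut off far away, and take positive parts. Minimality gives
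\[
0\le\int_{\R^2}r^{s-1}G\cdot(-\Delta)^s(r^{s-1}G+2u)\,dx .
\]
In the variables $(\tau,\theta)$ this reads
\begin{equation}\label{cyl}
0\le\int e^{2z\tau}\la\varphi^{t(\tau)},A_z\varphi^{t(\tau)}\ra\,d\tau+\int\la G,(A_0-A_z)G\ra\,d\tau+D(G),
\end{equation}
where, in terms of Fourier coefficients in $\theta$,
\[
D(G)=c\sum_\nu\iint|G_\nu(\tau)-G_\nu(\tau')|^2\,\mathsf k_\nu(\tau-\tau')\,d\tau\,d\tau'.
\]
The binomial expansion of $|1-e^{-|\tau|+i\theta}|^{-2-2s}$ shows that $\mathsf k_\nu\ge0$. Therefore, by \eqref{diff} and \eqref{symbol},
\[
\int\tau^2\mathsf k_\nu\,d\tau\le2\big(A_0(\nu)-A_1(\nu)\big)\le C(1+|\nu|)^{2s-2},
\]
and so $D(G)\le C\int\|\p_\tau G\|_{H^{s-1}}^2d\tau$.

As $\eps\to0$, we have $G/\eps\to\xi v$ in $C^1(\R;H^{s-1})$, and $A_0-A_z$ has order $2s-2$. The term of order $\eps$ in \eqref{cyl} must vanish, since $\eps$ has either sign. Since $\la v,(A_0-A_z)v\ra=q_0(v)-q_z(v)$, the terms of order $\eps^2$ give
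\[
0\le Q(v)\int\xi^2+C\|v\|_{H^{s-1}}^2\int(\xi')^2 .
\]
Replace $\xi$ by $\xi(\cdot/R)$ and let $R\to\infty$.
\end{proof}

\section{Classification of planar cones}\label{sec4}

Fix an arc $I=(0,\omega)$ with $0<\omega\le\pi$, and let $\Sigma$ be the sector over it. The indices $1,2$ refer to the endpoints $p_1=(1,0)$ and $p_2=(\cos\omega,\sin\omega)$. Put
\[
d_1=r\sin\theta,\quad d_2=r\sin(\omega-\theta),\quad z_\omega=1-s+\gamma(\omega),\quad\lambda_z=z^2-(1-s)^2 .
\]
Note that $z_\pi=1$, and $z_\omega>1$ if $\omega<\pi$.

Let $v\in H^s$ be supported in $\overline I$, and let $V$ be the Poisson extension of $r^{s-1+z}v$. Then $\la v,A_zv\ra$ is a positive multiple of $\int_{\mathbb S^2}(|\nabla_{\mathbb S^2}V|^2-\lambda_zV^2)$. The first eigenvalue of the slit sphere is $\lambda_{z_\omega}$. Hence $A_z$ is coercive on such functions if $|z|<z_\omega$, and nonnegative if $|z|=z_\omega$. Since its kernel is negative, the maximum principle holds in $I$ for $|z|<z_\omega$.

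For $|z|<z_\omega$ there is therefore a unique $v_1^z\in\E_{s-1}(I)$ with
\[
A_zv_1^z=0\ \text{ in }I,\qquad f_1(v_1^z)=1,\qquad f_2(v^z_1)=0 .
\]
It is positive in $I$ and increases with $\omega$. Let $v_2^z(\theta)=v_1^z(\omega-\theta)$, and define
\[
\kappa(z)=-g_1(v_1^z),\qquad m(z)=g_2(v_1^z)\ge0 .
\]
Theorem \ref{class} is a consequence of the next two estimates.

\begin{prop}\label{kappa}
If $\omega<\pi$, then $\kappa(0)\le m(0)$ and $\kappa(0)\le\frac1\pi+\frac s2\cot\frac\omega2$.
\end{prop}

\begin{prop}\label{curv}
Let $I$ be one of the arcs of a planar minimal cone which is not flat. Then $\omega<\pi$, and the coefficients \eqref{beta} of the corresponding component at the endpoints of $I$ satisfy
\[
\beta_1<0,\qquad\beta_2<0,\qquad\beta_1+\beta_2\le-2(1+s)\cot\omega .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{class}]
Suppose the cone is not flat and has $\ell$ arcs. They are shorter than $\pi$, so $\ell\ge3$. If $\ell=3$, the arcs carry three different components. Then $\gamma(\omega)$ is the same for all three, so the angles are equal. The coefficients $a_p$ match, so the cone is a multiple of a rotated $Y$.

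Let $\ell\geq4$. On each arc we use the functions $v_1=v_1^0$ and $v_2=v_2^0$, and write $\kappa=\kappa(0)$, $m=m(0)$. Thus
\[
q_0(v_1)=q_0(v_2)=\kappa,\qquad q_0(v_1+v_2)=2(\kappa-m)\le0 .
\]
If $v$ and $w$ have the same sign and live on different arcs of one set $\Omega_i$, then
\begin{equation}\label{subadd}
q_0(v+w)=q_0(v)+q_0(w)-2\la v,K_0*w\ra\le q_0(v)+q_0(w).
\end{equation}

If $\ell=4$, take $v=\pm(v_1+v_2)$ on each arc, with alternating signs. Arcs of the same component are opposite, so they receive the same sign. Hence
\[
Q(v)\le\sum_I\big(2(\kappa-m)+\beta_1+\beta_2\big)<0,
\]
contrary to Proposition \ref{stab}.

If $\ell\ge5$, define a test function $v^I$ for each arc $I$. It equals $v_1+v_2$ on $I$. On each of the two neighboring arcs it equals $-v_1$ or $-v_2$, whichever is singular at the endpoint shared with $I$. It is zero elsewhere. Neither neighbor carries the component of $I$, so \eqref{subadd} applies. Summing over $I$,
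\[
\frac12\sum_IQ(v^I)\le\sum_I(2\kappa-m+\beta_1+\beta_2)\le\sum_I\Big(\frac1\pi+\frac s2\cot\frac\omega2-2(1+s)(\cot\omega)^+\Big).
\]
On $(0,\pi)$ we have $\cot\frac\omega2\le1+2(\cot\omega)^+$ and $(\cot\omega)^+\ge\frac\pi2-\omega$. The angles add up to $2\pi$, so the last sum is at most
\[
\ell\Big(\frac1\pi+\frac s2\Big)-(2+s)(\ell-4)\frac\pi2\le(2+s)\Big(\frac{3\ell}{10}-(\ell-4)\frac\pi2\Big)<0 .
\]
This again contradicts Proposition \ref{stab}.
\end{proof}

\subsection{Proof of Proposition \ref{kappa}} By \eqref{diff} and \eqref{green}, for $0\le z<z_\omega$,
\begin{equation}\label{res}
\begin{aligned}
\kappa(0)-\kappa(z)&=\la v_1^0,(K_z-K_0)*v_1^z\ra,\\
m(z)-m(0)&=\la v_2^0,(K_z-K_0)*v_1^z\ra .
\end{aligned}
\end{equation}
By coercivity, $v_1^z-v_1^0$ depends continuously on $z$ in $H^s$. Hence $m$ is continuous.

\emph{Step 1: the second inequality.} By \eqref{symbol}, $A_{1/2}$ has multipliers $\Gamma(|\nu|+\frac12+s)/\Gamma(|\nu|+\frac12-s)$. It is the conformal fractional Laplacian of the circle, conjugate to $(-\p_t^2)^s$ by stereographic projection. Transplanting the $s$-harmonic function $t_+^{s-1}$, we find
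\[
v_1^{1/2}=c\,\sin^{s-1}\frac\theta2\,\sin^s\frac{\omega-\theta}2,\qquad\kappa(\tfrac12)=\frac s2\cot\frac\omega2 .
\]
For $\omega=\pi$, integrating the Martin kernel $x_2^s|x-tp_1|^{-2}$ over $t>0$ gives $v_1^0=(1-\theta/\pi)\sin^{s-1}\theta$. In that case $\kappa(0)-\kappa(\frac12)=1/\pi$. By \eqref{res}, this difference increases with $\omega$, and the inequality follows.

\emph{Step 2: a supersolution.} On the double sector $\{d_1d_2>0\}$ let
\[
W_1=|d_1|^{s-1}|d_2|^s,\qquad W_2=|d_1|^s|d_2|^{s-1},
\]
and extend them by zero. On almost every line through a point of $\Sigma$, the function $W_1=|d_2|^{2s-1}(d_1/d_2)_+^{s-1}$ is a Kelvin transform of $t_+^{s-1}$. Since $(-\Delta)^s$ is an average of one-dimensional operators, $W_1$ is $s$-harmonic in $\Sigma$, and so is $W_2$. Equivalently,
\begin{equation}\label{W}
(-\Delta)^s(W_j1_\Sigma)(x)=c_s\int_\Sigma\frac{W_j(\xi)}{|x+\xi|^{2+2s}}\,d\xi>0\qquad(x\in\Sigma).
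\end{equation}
The angular part of $W_11_\Sigma/\sin^s\omega$ corresponds to $z=s$, and has $f_1=1$, $f_2=0$, $g_2=1/\sin\omega$. Pairing it with $v_2^s$ in \eqref{green} gives $m(s)<1/\sin\omega$. Thus the function
\[
\sigma(z)=s\,m(z)\sin\omega
\]
satisfies $\sigma(s)<s$.

\emph{Step 3: shifting $z$.} Let $V_j^z=r^{s-1+z}v_j^z$ and $z\in[s,1]$. The directional derivative $\p_{p_1}V_1^z$ is locally integrable, homogeneous, and $s$-harmonic in $\Sigma$. Its angular part is
\[
(s-1+z)\cos\theta\,v_1^z-\sin\theta\,(v_1^z)'\in\E_{s-1}(I),
\]
with $f_1=z$, $g_1=(1-z)\kappa(z)$ and $f_2=\sigma(z)$. By uniqueness and symmetry,
\begin{equation}\label{shift}
\p_{p_1}V_1^z=zV_1^{z-1}+\sigma(z)V_2^{z-1},\qquad\p_{p_2}V_2^z=zV_2^{z-1}+\sigma(z)V_1^{z-1}.
\end{equation}
Comparing the coefficients $g_1$ at $z=1$ gives $\kappa(0)=\sigma(1)m(0)$. So it suffices to prove $\sigma(1)\le1$.

Otherwise, by Step 2, $\sigma(z)=z$ for some $z\in(s,1)$. The two derivatives in \eqref{shift} then coincide. Hence $V_1^z=\p_{p_2}\Psi$ and $V_2^z=\p_{p_1}\Psi$, where, by Euler's identity,
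\[
\Psi=\frac{d_1V_1^z+d_2V_2^z}{(s+z)\sin\omega}.
\]
The function $\Psi$ is nonzero and homogeneous of degree $s+z\in(2s,1+s)$, with angular part in $\E_s(I)$. The convergent integral
\[
c\,|y|^{2s}\int\Psi(\xi)\Big((|x-\xi|^2+y^2)^{-1-s}-|\xi|^{-2-2s}\Big)d\xi
\]
extends it to a homogeneous function which is $L$-harmonic for $y\ne0$. The conormal derivative of the extension is constant on $\Sigma$, because $\nabla\Psi$ is $s$-harmonic there. It is homogeneous of degree $z-s\neq0$, so it is zero.

We have found an eigenfunction of the slit sphere with degree in $(2s,1+s)$. But the first eigenfunction has degree $\gamma(\omega)<2s$. By min-max, the degree of the second is at least its value for $\omega=\pi$, which is at least $1+s$ by Lemma \ref{edge}. This is a contradiction. \qed

\subsection{Proof of Proposition \ref{curv}} We need two lemmas.

\begin{lem}\label{logconvex}
For $|z|<1+s$, the kernel $K_z$ is log-convex on $(0,2\pi)$.
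\end{lem}

\begin{proof}
Direct computation gives $\mathsf k_{\tau\tau}+\mathsf k_{\theta\theta}+2(1+s)\cot\theta\,\mathsf k_\theta=(1+s)^2\mathsf k$. Hence $G=K_z'/K_z$ solves
\[
G'=(1+s)^2-z^2-G^2-2(1+s)\cot\theta\,G .
\]
We have $G(\pi)=0$, so $G'(\pi)>0$. Also $G>0$ on $(\pi,2\pi)$. At a first zero of $G'$ in that interval we would have $G''=2(1+s)G/\sin^2\theta>0$, which is impossible. We conclude by symmetry about $\pi$.
\end{proof}

\begin{lem}\label{ratio}
For $0\le z<z_\omega$, the quotient $v_2^z/v_1^z$ is nondecreasing on $I$.
\end{lem}

\begin{proof}
We use a planar nodal domain argument, as in \cite{FL}. If the claim fails, some $v=tv_1^z-v_2^z$ with $t>0$ satisfies $v(\theta)<0<v(\theta')$, where $0<\theta<\theta'<\omega$. Let $V$ be the Poisson extension of $r^{s-1+z}v$, restricted to the upper hemisphere. By the Poisson formula, off the slit $V$ is positive near $p_1$ and negative near $p_2$.

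Every component of $\{V>0\}$ reaches $p_1$. Otherwise the restriction of $V$ to it would be a test function with Rayleigh quotient $\lambda_z<\lambda_{z_\omega}$. Likewise, every component of $\{V<0\}$ reaches $p_2$. So there are disjoint curves in the hemisphere from $\theta'$ to $p_1$ and from $\theta$ to $p_2$. This contradicts the Jordan curve theorem.
\end{proof}

Let $u=r^\gamma\varphi$ now denote the trace of the component carried by $I$, and let $z=1-s+\gamma$. By Lemma \ref{cones} and domain monotonicity, $s<\gamma\le\gamma(\omega)$. Hence $\omega<\pi$. Moreover $z<z_\omega$, unless $I$ is the only arc of this component.

\emph{Step 1: $\beta_1<0$.} Up to positive constants, the Poisson kernel and the Green function of $(-\Delta)^s$ in $\{x_2>0\}$ are
\[
\mathsf P(x,\xi)=\frac{x_2^s|\xi_2|^{-s}}{|x-\xi|^2},\qquad \mathsf G(x,\xi)=\frac{s\,4^{-s}}{|x-\xi|^{2-2s}}\int_0^{4x_2\xi_2/|x-\xi|^2}\frac{t^{s-1}}{1+t}\,dt .
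\]
The function $E=-(-\Delta)^su$ is homogeneous of degree $\gamma-2s$. It vanishes where $u>0$, is positive in the interior of $\{u=0\}$, and is $O(\dist^{-s})$ near the nodal rays. For $x_2>0$ we have, with $c,c'>0$,
\[
u(x)=c\int_{\xi_2<0}\Big(\mathsf P(x,\xi)-\frac{x_2^s|\xi_2|^{-s}}{|\xi|^2}\Big)u\,d\xi-c'\int_{\xi_2>0}\Big(\mathsf G(x,\xi)-\frac{x_2^s\xi_2^s}{|\xi|^2}\Big)E\,d\xi .
\]
Indeed, the integrals converge because $s<\gamma<1+s$. The difference of the two sides, extended by zero, is locally bounded, $s$-harmonic in the half-plane, and homogeneous of degree $\gamma\in(s,2s)$. It vanishes by Lemma \ref{edge}.

Both densities vanish near $p_1$, so we may expand at $x=(1,t)$ as $t\downarrow0$. The coefficient of $t^{1+s}$ is
\[
b_1=-2c\int_{\xi_2<0}\frac{|\xi_2|^{1-s}u}{|\xi-p_1|^4}\,d\xi-2c'\,\frac{1-s}{1+s}\int_{\xi_2>0}\frac{\xi_2^{1+s}E}{|\xi-p_1|^4}\,d\xi .
\]
The last integral is positive since $\omega<\pi$. Hence $\beta_1<0$, and likewise $\beta_2<0$. The strict sign is where $s<1$ enters.

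\emph{Step 2: reduction to an odd solution.} We claim that there is $w\in\E_{s-1}(I)$, odd about $\omega/2$, with
\begin{equation}\label{odd}
A_zw=0\ \text{ in }I,\qquad f_1(w)=1,\qquad\beta_1+\beta_2\le2g_1(w).
\end{equation}
If $I$ is the only arc of the component, then $\varphi$ is even about $\omega/2$, and we take $w=\varphi'/(sa_1)$.

Otherwise $z<z_\omega$. In $I$ we have $A_z(\varphi1_I)=F$, where $F=K_z*(\varphi-\varphi1_I)$ is positive and smooth on $\overline I$. It is log-convex by Lemma \ref{logconvex}, since log-convexity is preserved by positive combinations. Apply \eqref{green} to $v_j^z$ and to $\varphi1_I$ or its derivative. With $\kappa=\kappa(z)$ and $m=m(z)$, we get $\la v_j^z,F\ra=a_j$ and
\[
\la v_1^z,F'\ra=s\big((\beta_1+\kappa)a_1+ma_2\big),\qquad\la v_2^z,F'\ra=-s\big((\beta_2+\kappa)a_2+ma_1\big).
\]
Therefore
\[
s\Big(\beta_1+\beta_2+2\kappa+m\Big(\frac{a_2}{a_1}+\frac{a_1}{a_2}\Big)\Big)=\frac{\la v_1^z,F'\ra}{\la v_1^z,F\ra}-\frac{\la v_2^z,F'\ra}{\la v_2^z,F\ra}\le0 .
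\]
The inequality is Chebyshev's, for the measure $v_1^zF\,d\theta$ and the nondecreasing functions $F'/F$ and $v_2^z/v_1^z$. So $\beta_1+\beta_2\le-2(\kappa+m)$, and $w=v_1^z-v_2^z$ satisfies \eqref{odd}.

In both cases $w\ge0$ on $(0,\omega/2)$. To see this, let $\zeta$ and $\eta$ be the positive and negative parts of $w1_{(0,\omega/2)}$, and let a star denote reflection about $\omega/2$. Testing the equation with $\eta$ gives
\[
\la\eta,A_z\eta\ra+\la\eta,K_z*\eta^*\ra+\la\eta,K_z*(\zeta-\zeta^*)\ra=0 .
\]
All three terms are nonnegative, and the second is positive unless $\eta=0$.

\emph{Step 3: a barrier.} Let $\Phi=(\sin\theta\sin(\omega-\theta))^s1_I$. Its derivative is odd about $\omega/2$ and positive on $(0,\omega/2)$. We claim that $A_z\Phi'\ge0$ on $(0,\omega/2)$.

By \eqref{diff} and the monotonicity of the kernel, $A_t\Phi'$ decreases there as $t$ increases. So it suffices to consider its limit as $t\uparrow1+s$. Now $A_t\Phi'$ is the angular component of $(-\Delta)^s\nabla(r^{s-1+t}\Phi)$ on the unit circle, and
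\[
\nabla(r^{s-1+t}\Phi)\to s\,(W_1\nabla d_1+W_2\nabla d_2)1_\Sigma .
\]
By \eqref{W} and an integration by parts,
\[
\lim_{t\uparrow1+s}A_t\Phi'(\theta)=-\lim_{t\uparrow1+s}\int_IK_t(\pi+\theta-\theta')\Phi'(\theta')\,d\theta' .
\]
The kernel on the right increases with $|\theta-\theta'|<\pi$. Pairing $\theta'$ with $\omega-\theta'$ shows that the right side is nonnegative for $\theta<\omega/2$, as claimed.

The function $\psi=\Phi'/(s\sin^s\omega)$ has $f_1=1$ and $g_1=-(1+s)\cot\omega$. By \eqref{green},
\[
0\le[w,\psi]_z=2\big(g_1(\psi)-g_1(w)\big).
\]
Together with \eqref{odd}, this completes the proof. \qed

\section{The linearized problem}\label{sec5}

We return to $n\ge2$. For a minimizer $u$, let $\Reg$ and $\Tri$ be the sets of nodal points at which some tangent cone is a flat or a triple model, respectively. They are disjoint, since the frequencies differ. Let $\Sing$ be the rest of $\N(u)$. By Theorem \ref{class}, no tangent cone at a point of $\Sing$ has a spine of dimension $n-2$ or more. Almgren's stratification theorem \cite{W} therefore gives
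\begin{equation}\label{dimS}
\dim_{\mathcal H}\Sing\le n-3,\qquad\Sing=\emptyset\ \text{ if }n=2 .
\end{equation}

From now on $P$ is $U$ or $Y$, and $\gamma$ is its degree. Let $\PP$ be the orbit of $P$ under rigid motions of $\R^n$ and multiplication by positive constants. The \emph{faces} of $P$ are the hyperplane $\N(U)$, or the three open half-hyperplanes of $\N(Y)$. Let $\|w\|_{x,r}$ be the root mean square of $w$ over $B_r(x)$.

For $x$ in the closed set $Z(u)=\{\gamma_u\ge\gamma\}$, define the \emph{excess}
\[
e_u(x,r)=\inf_{P'}\Big(\frac{\|u-P'\|_{x,r}}{\|P'\|_{x,r}}+\frac1r\sup_{\N(u)\cap B_r(x)}\dist(\cdot,\N(P'))\Big),
\]
where $P'\in\PP$ has $x$ on its spine. For $P=U$ we have $Z(u)=\N(u)$.

\subsection{Persistence of the models}

\begin{lem}\label{persist}
Let $u^j\in\M(B_4)$ converge in $L^2$ to $P$, completed by zero components. Then, for large $j$:
\begin{enumerate}
\item $Z(u^j)\cap B_2$ lies within $o(1)$ of the spine of $P$, and its orthogonal projection covers the unit ball of the spine;
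\item $e_{u^j}(x,r)=o(1)$, uniformly for $x\in Z(u^j)\cap B_1$ and $r\le1$;
\item the additional components of $u^j$ have zero trace in $B_{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove the lemma first for $U$ and then for $Y$.

(1) The first assertion is upper semicontinuity. For $U$, the second holds because every segment joining the two phases contains a nodal point.

For $Y$, consider small two-dimensional discs centered on the spine and orthogonal to it. The closures of the sets $\{u_i^j>0\}\cap\R^n$ cover such a disc, since $\N(u^j)$ has empty interior by Lemma \ref{cones}(1). By uniform convergence and the flat case of (3), Lemma \ref{top} applies. So some point of the disc lies in three closures. By the flat case of (3), that point is not in $\Reg$. For almost every disc it is not in $\Sing$ either, by \eqref{dimS}. Hence it is in $\Tri\subset Z(u^j)$. Since $Z(u^j)$ is closed, it meets every disc.

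(2) First, a normalized minimal cone of degree $\gamma$ which is close enough to $\PP$ belongs to $\PP$. Indeed, by (1) its spine has at least the dimension of the spine of $P$. So it is a model, by Lemma \ref{cones} and Theorem \ref{class}.

For $x\in Z(u^j)\cap B_1$ and $r\le2$ we have $\gamma\le N(x,r)\le\gamma+o(1)$. Thus every limit of normalized rescalings about such points is a minimal cone of degree $\gamma$. The distance of the rescaling from $\PP$ is continuous in $r$ and small at $r=1$. By the previous paragraph, it tends to zero uniformly for $r\le1$. Uniform convergence controls the second term of the excess.

(3) Suppose an additional component is positive at $\xi_j\in B_{1/2}\cap\R^n$. Rescale about the point of $Z(u^j)$ nearest to $\xi_j$, by its distance from $\xi_j$. By (1) and (2), a subsequence of the rescalings converges to an element of $\PP$, and the images of $\xi_j$ converge to a point off its spine. At that point either another component is positive, or $P=Y$ and the point is on a face. The first case contradicts segregation. The second contradicts the flat case of (3).
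\end{proof}

\subsection{Jacobi fields} In the rest of this section, all maps have the same number of components as $P$.

Near a point of a face, choose coordinates $(x',x_n)$ in which the face is $\{x_n=0\}$. Label by $\pm$ the components whose traces are positive for $\pm x_n>0$. Write $U_\pm=\rho^s\Theta_\pm$. For a map $w$, let $h_\pm[w](x',\rho)\,\rho^{s-1}\Theta_\pm$ be the orthogonal projection of $w_\pm$ onto $\Theta_\pm$, on the circle with given $x'$ and $\rho$. Put
\[
h[w]=\tfrac12\big(h_+[w]-h_-[w]\big).
\]
The components $P_\pm$ are mirror images, so $h[P]=0$. By Lemma \ref{edge} and scaled derivative estimates, there is a smooth $a(x')>0$ such that
\begin{equation}\label{expP}
P_\pm=aU_\pm+O(\rho^{1+s}),\quad\p_nP_\pm=\pm sa\rho^{s-1}\Theta_\pm+O(\rho^s),\quad\nabla_{x'}P_\pm=O(\rho^s).
\end{equation}
The harmonic function $h[\p_nP]$ has boundary values $sa$, so it is smooth up to $\rho=0$. Let $\hat\beta=\p_\rho h[\p_nP]/(sa)$ on $\{\rho=0\}$. For $U$ we have $\hat\beta=0$. For $Y$, it is the constant $\beta$ of \eqref{beta} divided by the distance to the spine.

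\begin{defn}[Jacobi fields]
A \emph{Jacobi field} is a map $v$, defined off the spine if $P=Y$, with the following properties. Each $v_i$ is $L$-harmonic in $\{P_i>0\}$ and vanishes continuously on the relative interior of $\{P_i=0\}\subset\R^n$. Near each point of a face, $|v_\pm|\le C\rho^{s-1}$, the functions $h_\pm[v]$ are smooth up to $\rho=0$, and
\begin{equation}\label{jac}
h_+[v]+h_-[v]=0,\qquad\p_\rho h[v]=\hat\beta\,h[v]\qquad\text{on }\{\rho=0\}.
\end{equation}
\end{defn}

By Lemma \ref{edge}, a Jacobi field has expansions $v_\pm=(f_\pm\rho^{s-1}+g_\pm\rho^s)\Theta_\pm+O(\rho^{1+s})$. In these terms, \eqref{jac} reads
\begin{equation}\label{jac2}
f_++f_-=0,\qquad g_+-g_-=2\hat\beta f_+ .
\end{equation}

\begin{prop}[Linearization]\label{lin}
Let $B$ be a ball centered on a face and disjoint from the other faces. Let $u^j\in\M(B)$ and $\eps_j\to0$ satisfy
\[
\|u^j-P\|_{L^2(B)}\le C\eps_j,\qquad\N(u^j)\subset\{|x_n|\le C\eps_j\}.
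\]
Then a subsequence of $v^j=(u^j-P)/\eps_j$ converges in $L^2_{\rm loc}(B)$ to a Jacobi field $v$. Along it, if $x^j\in\N(u^j)$ converges to $x\in B$, then $-x_n^j/\eps_j\to h[v](x',0)/(sa(x'))$.
\end{prop}

\begin{proof}
\emph{Step 1: compactness.} By Lemma \ref{persist}(3), a third component has zero trace on compact subsets, so it solves a fixed linear problem. The same holds for $v^j_\pm$ away from the face.

Suppose $\N(u^j)\subset\{x_n\ge-t\eps_j\}$ in some ball centered on the face, and let $P^t=P(\cdot+t\eps_je_n)$. The functions $(u_+^j-P_+^t)^+$ and $(P_-^t-u_-^j)^+$ are $L$-harmonic where positive, hence $L$-subharmonic. Their $L^2$ norms are $O(\eps_j)$. So, in a smaller ball,
\begin{equation}\label{trap}
u_+^j\le P_+^t+C\eps_j,\qquad u_-^j\ge P_-^t-C\eps_j .
\end{equation}
The reverse inequalities hold if $\N(u^j)\subset\{x_n\le-t\eps_j\}$. Thus $|v^j|$ is bounded by a constant plus difference quotients of $P$, which converge in $L^2$. Hence a subsequence converges in $L^2_{\rm loc}$ to some $v$ with $|v|\le C\rho^{s-1}$. By Lemma \ref{edge}, the functions $h_\pm[v]$ are bounded and harmonic in $\{\rho>0\}$.

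Following \cite{BP}, let $\overline\zeta(x')$ and $\underline\zeta(x')$ be the largest and smallest limit points of $-x_n^j/\eps_j$, over nodal points $x^j\to(x',0)$. They are finite, and are upper and lower semicontinuous respectively. Apply \eqref{trap} near $x'$ with any $t>\overline\zeta(x')$, and its reverse with any $t<\underline\zeta(x')$. We obtain
\begin{equation}\label{squeeze}
\text{all limit values of $h_+[v]$ and $-h_-[v]$ at $(x',0)$ lie in }[sa\underline\zeta,\,sa\overline\zeta].
\end{equation}
Let $\overline h$ and $\underline h$ be the extensions of $h[v]$ to $\{\rho=0\}$ by $sa\overline\zeta$ and $sa\underline\zeta$. They are upper and lower semicontinuous.

\emph{Step 2: the viscosity condition.} We claim that if a smooth $\phi$ touches $\overline h$ from above at a point of $\{\rho=0\}$, then $\p_\rho\phi\ge\hat\beta\phi$ there.

Take the point as the origin. Choose a polynomial $t+b\cdot x'+M|x'|^2$ which touches $\overline\zeta$ strictly from above at $0$. The vector field
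\[
\xi(X)=-te_n+\big(x_nb-(b\cdot x')e_n\big)+M\big(2x_nX-|X|^2e_n\big)
\]
generates M\"obius maps preserving $\{y>0\}$. Let $\Psi_j$ be its flow at time $\eps_j$. For $x\in\N(u^j)$, the $n$-th coordinate of $\Psi_j^{-1}(x)$ is
\[
x_n+\eps_j(t+b\cdot x'+M|x'|^2)+O(\eps_j^2).
\]
Along a subsequence, its minimum over a small fixed ball is $o(\eps_j)$ and is attained at points tending to $0$. So, after composing $\Psi_j$ with a translation of size $o(\eps_j)$, the nodal set of
\[
\tilde u^j=|\Psi_j'|^{(n-2s)/2}\,u^j\circ\Psi_j
\]
lies in $\{x_n\ge0\}$ near $0$, and touches $\{x_n=0\}$ at a point $\tilde x_j\to0$. Here $|\Psi_j'|$ is the conformal factor. This Kelvin transformation preserves $L$-harmonicity.

The function $\tilde u_+^j$ is $L$-subharmonic and vanishes where $U_+$ does. The function $\tilde u_-^j$ is nonnegative, and $L$-harmonic where $U_->0$. By Green's identity, the quantities
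\[
J_\pm(r)=r^{-n-1}\int_{\p B_r(\tilde x_j)}\tilde u_\pm^jU_\pm
\]
are monotone: $J_+$ is nondecreasing and $J_-$ is nonincreasing.

In particular $J_-(0^+)>0$, so the frequency of $u^j$ at $\Psi_j(\tilde x_j)$ is at most $s$. By Lemma \ref{cones}, every blow-up of $\tilde u^j$ at $\tilde x_j$ is flat, and by the touching it is a multiple of $U$. Hence $J_+/J_-\to1$ as $r\to0$. It follows that $J_+(r)\ge J_-(r)$ for all $r$ below a radius independent of $j$.

For $P$ the two integrals are equal. Moreover, $(\tilde u^j-P)/\eps_j$ converges in $L^2$ near $0$ to
\[
w=v+\xi\cdot\nabla P+(n-2s)Mx_nP .
\]
Integrating in $r$ and passing to the limit, we obtain
\[
\int_{\{|x'|^2+\rho^2<r^2,\ \rho>0\}}h[w]\,\rho\,dx'd\rho\ge0\qquad\text{for all small }r .
\]
On the other hand, by \eqref{expP},
\[
h[w]\le\phi-t\,h[\p_nP]-sa(0)\,b\cdot x'+O(|x'|^2+\rho^2).
\]
The right side vanishes at the origin, and terms linear in $x'$ integrate to zero. Therefore $\p_\rho\phi(0)\ge t\,\p_\rho h[\p_nP](0)=\hat\beta(0)\phi(0)$, as claimed. The symmetric statement holds for $\underline h$.

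\emph{Step 3: regularity.} Reflect evenly in $\rho$. By Step 2, if a constant $M$ exceeds $-\hat\beta\overline h$ on $\{\rho=0\}$ in some ball, then no smooth function touches $\overline h+M|\rho|$ from above at a point of $\{\rho=0\}$. So $\overline h+M|\rho|$ is subharmonic in that ball. Similarly, $\underline h-M|\rho|$ is superharmonic if $M>\hat\beta\underline h$.

Taking $M$ large, we see that $\Delta h[v]$ is a measure on $\{\rho=0\}$ with bounded density. Hence $h[v]$ extends continuously. Subharmonic and superharmonic functions are the limits of their averages, so $\overline h=\underline h$. This proves the last assertion of the proposition.

Taking $M$ nearly optimal in small balls now shows that the density is $2\hat\beta h[v]$. This is the weak form of the second condition in \eqref{jac}, so $h[v]$ is smooth up to $\rho=0$. By \eqref{squeeze}, $h_+[v]$ and $-h_-[v]$ have the same boundary values as $h[v]$, and they are smooth too.
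\end{proof}

\subsection{A Liouville theorem}

\begin{prop}\label{liouville}
There is $\alpha\in(0,1)$, depending only on $s$, with the following property. Let $v$ be an entire Jacobi field with $\|v\|_{0,R}\le CR^{\gamma+\alpha}$ for $R\ge1$. If $P=Y$, assume also that $\|v\|_{x,r}\le Cr^{\gamma-1}$ for $r\le1$, locally uniformly for $x$ on the spine. Then $v$ is tangent to $\PP$ at $P$, that is, $v=cP+\xi\cdot\nabla P$ for an infinitesimal rigid motion $\xi$ of $\R^n$.
\end{prop}

\begin{proof}
Let $P=U$. By Lemma \ref{edge}, $v_\pm=h_\pm[v]\rho^{s-1}\Theta_\pm$, where $h_\pm[v]$ are harmonic with growth of order at most $1+\alpha<2$. By \eqref{jac} and reflection, $h[v]$ is affine in $x'$, and $h_+[v]+h_-[v]$ is a multiple of $\rho$. This is the assertion.

Let $P=Y$. Write $x''=(x_3,\dots,x_n)$, $r=|(x_1,x_2,y)|$ and $z_*=1-s+\gamma>1$.

\emph{Step 1: the angular operator.} Let $D$ be the nonnegative spherical part of $L$, acting on even functions in $L^2(\mathbb S^2;\R^3)$, with Dirichlet condition on $\{Y_i=0\}$ for the $i$-th component. It has compact resolvent, and its domain consists of bounded functions. Its lowest eigenvalue is $\lambda_{z_*}$, with eigenspace $\{(t_1Y_1,t_2Y_2,t_3Y_3)\}$.

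The Poisson extensions of the six functions $r^{s-1}v_j^0$, two for each sector, are $O(\rho^{s-1})$ and hence lie in $L^2(\mathbb S^2)$. Add them to the domain of $D$. On the enlarged domain the twelve coefficients $f_\pm,g_\pm$ are defined; on the domain of $D$, the $g_\pm$ are given by Green's formula against the added functions. The boundary form is a multiple of $\sum(f\tilde g-g\tilde f)$.

The six conditions \eqref{jac2} define a Lagrangian subspace for this form. They therefore define a self-adjoint operator $J$, whose resolvent differs from that of $D$ by an operator of finite rank. In particular, $J$ has a complete orthonormal system of eigenfunctions and discrete spectrum.

\emph{Step 2: its low spectrum.} The translation fields $\p_eY$, $e\in\R^2$, are eigenfunctions with eigenvalue $\lambda_{z_*-1}$. The fields $Y$ and $\p_\theta Y$ have eigenvalue $\lambda_{z_*}$. We claim that these span all eigenfunctions $\Phi$ with eigenvalue $\lambda\le\lambda_{z_*}$.

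The admissible data $f$ form a three-dimensional space. Under the threefold rotational symmetry, it splits into the invariant line, given by $\p_\theta Y$, and a plane, given by the translations.

Let $\lambda<\lambda_{z_*}$. Splitting $\Phi$ in the same way, we may assume that it has the same data $f$ as a rotation or translation field $\Xi$, with eigenvalue $\lambda'\le\lambda_{z_*}$. Then $\Phi-\Xi$ is in the domain of $D$, and
\[
\Phi=(D-\lambda')(D-\lambda)^{-1}\Xi .
\]
This operator is bounded and nonnegative, and $\Phi\neq0$. So $\Phi$ is not orthogonal to $\Xi$. Hence $\lambda=\lambda'$ and $\Phi=\Xi$.

Let $\lambda=\lambda_{z_*}$. Green's formula against each $Y_i$ shows that the two coefficients $f$ of each sector are opposite. After subtracting a multiple of $\p_\theta Y$, we have $f=0$, so $\Phi=(t_iY_i)$. By \eqref{jac2} the $t_i$ are equal. The claim is proved.

We fix $\alpha\in(0,1)$ so that all remaining eigenvalues are $\lambda_z$ with $z>z_*+\alpha$.

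\emph{Step 3: separation of variables.} For an eigenfunction $\Phi$ with eigenvalue $\lambda_z$, $z>0$, let
\[
c(r,x'')=r^{1-s}\int_{\mathbb S^2}v(r\,\cdot,x'')\cdot\Phi .
\]
Apply Green's identity to $v$ and $\eta(r,x'')\Phi$, outside thin tubes around the faces, with $\eta$ compactly supported in $\{r>0\}$. Both functions have expansions satisfying \eqref{jac2}, so the boundary terms tend to zero. We get
\[
c_{rr}+\frac{c_r}r+\Delta_{x''}c=\frac{z^2}{r^2}\,c\qquad(r>0).
\]
The bound near the spine and interior estimates give $|c|+r|\nabla c|\le Cr^{z_*-1}$ locally. So $c$ vanishes at $r=0$ and has locally finite energy for the measure $r\,dr\,dx''$. In mean square it grows at most like $R^{z_*+\alpha}$.

Caccioppoli's inequality, applied to iterated difference quotients, shows that $c$ is a polynomial in $x''$. Solving the resulting ordinary differential equations, $c$ is $r^z$ times a polynomial in $(r^2,x'')$. By the growth bound, this polynomial is zero if $z>z_*+\alpha$, constant if $z=z_*$, and affine in $x''$ if $z=z_*-1$.

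So $v$ is a combination of $Y$, $\p_\theta Y$, $\p_iY$ and $x_l\p_iY=(x_l\p_i-x_i\p_l)Y$, with $i\le2<l$.
\end{proof}

\section{Decay of the excess}\label{sec6}

\begin{thm}[Decay]\label{decay}
There are $\eps,C>0$ such that, if $u\in\M(B_4)$ has the same number of components as $P$ and $\|u-P\|_{L^2(B_4)}\le\eps$, then
\[
e_u(x,r)\le Cr^\alpha\qquad\text{for }x\in Z(u)\cap B_{1/2},\ r\le\tfrac12 .
\]
\end{thm}

\begin{proof}
We blow up at a worst point and scale, as in \cite{S2}. The weight is chosen so that it also controls the smaller scales. This prevents concentration on the spine.

\emph{Step 1: choice of the scale.} Suppose $u^j\to P$ violates the estimate with $C=j$, and write $e_j=e_{u^j}$. For suitably small $\sigma_j>0$, the numbers
\[
M_j=\sup\Big\{\frac{e_j(x,r)}{\max\{r/(1-|x|),\sigma_j\}^\alpha}\ :\ x\in Z(u^j)\cap B_1,\ 0<r\le1-|x|\Big\}
\]
are finite and tend to infinity. Choose $(x_j,r_j)$ at which the quotient is at least $M_j/2$, and let $\eps_j=e_j(x_j,r_j)>0$. By Lemma \ref{persist}, $\eps_j\to0$. Hence also $r_j/(1-|x_j|)\to0$.

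After a similarity and a normalization, we may assume that $x_j=0$, $r_j=1$, and that $P$ realizes $e_j(0,1)=\eps_j$ up to a factor $2$. For every $R$ and all large $j$,
\begin{equation}\label{allscales}
e_j(x,r)\le3\eps_j\max\{1,r\}^\alpha\qquad\text{for }x\in Z(u^j)\cap B_R,\ 0<r\le R .
\end{equation}

\emph{Step 2: bounds.} Let $P^j_{x,r}$ be models which realize the bound \eqref{allscales} up to a factor $2$. Since $\nabla P\in L^2_{\rm loc}$, the orbit $\PP$ is a $C^1$ submanifold of $L^2(B_1)$. Consequently, for two nearby normalized models whose spines meet $B_{1/2}$, the $L^2(B_1)$ distance is comparable to the size of the smallest rigid motion and change of amplitude taking one to the other.

Compare the models at consecutive dyadic scales, and put $v^j=(u^j-P)/\eps_j$. For fixed $R\ge1$, $r\le1$ and large $j$, we find
\begin{equation}\label{b1}
\|v^j\|_{0,R}\le CR^{\gamma+\alpha},\qquad\|v^j\|_{0,r}\le Cr^\gamma\log(2/r),
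\end{equation}
and $\N(u^j)\cap B_R$ lies within $C_R\eps_j$ of $\N(P)$.

For $x\in Z(u^j)\cap B_R$, compare $P^j_{0,8R}$ with $P^j_{x,4R}$, and then descend to the scale $r$. We see that $P^j_{x,r}$ differs from $P$ by a translation of size $C_R\eps_j$, followed by a rotation about $x$ and a change of amplitude of size $C_R\eps_j\log(2/r)$. Hence
\begin{equation}\label{b2}
\|v^j\|_{x,r}\le C_Rr^{\gamma-1}.
\end{equation}

\emph{Step 3: the limit.} By Proposition \ref{lin}, a subsequence of $v^j$ converges in $L^2_{\rm loc}$ to a Jacobi field $v$, away from the spine if $P=Y$.

In that case, by Lemma \ref{persist}(1), the $r/2$-neighborhood of a bounded part of the spine is covered by $O(r^{2-n})$ balls $B_r(x)$ with $x\in Z(u^j)$. By \eqref{b2}, the integral of $|v^j|^2$ over it is $O(r^{2+2\gamma-2s})$. So the convergence holds in $L^2_{\rm loc}(\R^{n+1})$, and \eqref{b2} passes to the limit at all points of the spine.

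By Proposition \ref{liouville}, $v$ is tangent to $\PP$. By the second bound in \eqref{b1}, it has no translation part. So there are $P^j\in\PP$, with $0$ on their spines, such that $u^j-P^j=o(\eps_j)$ in $L^2_{\rm loc}$. Rotating and normalizing once more, we may assume $P^j=P$ and $v=0$.

The last assertion of Proposition \ref{lin} now shows that $\N(u^j)\cap B_1$ lies within $o(\eps_j)$ of $\N(P)$, except possibly near the spine of $Y$. In each ball $B_r(x)$ of the covering above, $P^j_{x,r}$ and $P$ have relative $L^2$ distance at most $C\eps_j$ for large $j$, with $C$ independent of $r$. So $\N(u^j)\cap B_r(x)$ lies within $Cr\eps_j$ of $\N(P)$. Altogether,
\[
\eps_j=e_j(0,1)\le Cr\eps_j+o(\eps_j),
\]
which is false for small $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{epsreg}]
By Lemma \ref{persist}(3), the additional components have zero trace near the origin. They are $O(|y|^{2s})$ there, so they do not affect tangent cones, and the remaining components form a minimizer. We discard them, rescale, and apply Theorem \ref{decay}.

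Summing over dyadic scales, we find at each $x\in Z(u)$ near the origin a unique tangent model $P_x\in\PP$. It approximates $u$ and $\N(u)$ in $B_r(x)$ with relative error $Cr^\alpha$, and it is close to $P$ if $\bar\eps$ is small. Compare $P_x$ and $P_{\bar x}$ at the scale $|x-\bar x|$. Their orientations differ by at most $C|x-\bar x|^\alpha$, and $\bar x$ lies within $C|x-\bar x|^{1+\alpha}$ of the spine of $P_x$. With Lemma \ref{persist}(1), this shows that $Z(u)$ is a $C^{1,\alpha}$ graph over the spine of $P$. The flat case is proved.

Let $P=Y$ and $\xi\in\N(u)\setminus Z(u)$ be near the origin. Let $x$ be the nearest point of $Z(u)$, and $r=|\xi-x|$. Then $\xi-x$ is orthogonal to the spine of $P_x$, and $\xi$ lies within $Cr^{1+\alpha}$ of a face of $P_x$.

The flat case therefore applies in $B_{cr}(\xi)$, for a small fixed $c$. There $\N(u)$ is the graph, over that face, of a function $\phi$ with
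\[
|\phi|\le Cr^{1+\alpha},\qquad[\nabla\phi]_{C^\alpha}\le Cr^{-\alpha}.
\]
By interpolation, $|\nabla\phi|\le Cr^{\alpha'}$ and $[\nabla\phi]_{C^{\alpha'}}\le C$ for some $\alpha'>0$. Since $P_x$ is H\"older continuous in $x$, the tangent planes of the three interfaces are uniformly H\"older continuous up to $Z(u)$. At $x\in Z(u)$ they are the planes of the faces of $P_x$. This is the assertion, with $\alpha'$ in place of $\alpha$.
\end{proof}

\section{Structure of the nodal set}\label{sec7}

\begin{proof}[Proof of Theorem \ref{main}]
Applying Theorem \ref{epsreg} to rescalings gives (1) and (2), and shows that $\Sing$ is relatively closed. The dimension bound is \eqref{dimS}.

Let $n=3$, and suppose distinct points $x_j\in\Sing$ converge to $x\in B$. Rescale about $x$ by $|x_j-x|$. A subsequence converges to a minimal cone, and the images of $x_j$ converge to a nodal point $\xi\ne0$ of that cone. Tangent cones at $\xi$ are invariant along a line, so they are models. Then Theorem \ref{epsreg} applies to the rescalings near $\xi$, contradicting $x_j\in\Sing$.

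It remains to construct the examples. We may take cylinders and add zero components, so it suffices to treat $n\in\{2,3\}$ and $k=n+1$. Suppose that $\Tri$ (if $n=2$) or $\Sing$ (if $n=3$) is empty for every such minimizer. Then every nodal point has a model tangent cone, and at most $n$ phases meet at any point.

Let $C_1,\dots,C_{n+1}$ be the closed cones over the facets of a regular simplex centered at $0$. Fix $\sigma$ with $(s-\frac12)^+<\sigma<s$. The functions $\phi_i=\dist(\cdot,\R^n\setminus C_i)^\sigma$ are segregated and lie in $H^s_{\rm loc}$. Choose bounded nonnegative $H^1$ extensions of them to $B_4$. Minimize the energy among segregated maps which agree with these on $\p B_4$ and on $\R^n\cap(B_4\setminus B_1)$. The minimizer $u$ is bounded, belongs to $\M(B_1)$, and is $L$-harmonic for $y\ne0$.

Let $x\in B_1\cap\R^n$, with $d=1-|x|$ small, and fix a small $\eta>0$. Then
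\begin{equation}\label{small}
|u(x,d/2)|\ge c\,d^\sigma,\qquad u_i(x,d/2)\le C_\eta d^s\quad\text{if }\dist(x,C_i)\ge\eta .
\end{equation}
For the first bound, note that within distance $3d$ of $x$ there is a ball of $\R^n\setminus B_1$, of radius $cd$, on which some $\phi_i\ge cd^\sigma$. For the second, $u_i$ is bounded and $L$-subharmonic near $x/|x|$, and vanishes there on a half-space of $\R^n$. Compare it with a solution in a slit ball and use Lemma \ref{edge}.

We claim that if $\dist(x,C_i)\ge\eta$ and $d$ is small enough, then the trace of $u_i$ vanishes near $x$. Otherwise, take counterexamples $x_j$ with $d_j\to0$, and consider
\[
u(x_j+d_j\,\cdot)/|u(x_j,d_j/2)|\in\M(B_1).
\]
By Harnack's inequality, these maps are bounded by a fixed negative power of $|y|$. By the local maximum principle for subsolutions, with a small exponent, they are locally bounded. A subsequence converges to a nonzero minimizer, whose $i$-th component vanishes identically by \eqref{small}. At the origin, this limit is either nonzero or has a model tangent cone. By uniform convergence in the first case and Theorem \ref{epsreg} in the second, the trace of $u_i$ vanishes near $x_j$ for large $j$. This proves the claim.

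Lemma \ref{top} now applies in a ball of radius slightly less than $1$. It gives a point at which $n+1$ phases meet, a contradiction.
\end{proof}

In particular, $Y$ occurs as a tangent cone. It is therefore minimal for every $s$, and the planar minimal cones are exactly the models.

\appendix
\section{Two auxiliary lemmas}

In the first lemma $\Theta=\Theta_+$, and $h\rho^{s-1}\Theta$ is the projection of $w$ defined in Section \ref{sec5}.

\begin{lem}\label{edge}
Let $w$ be $L$-harmonic in $B_1\setminus\{x_n\le0,\,y=0\}$ and vanish continuously on $\{x_n<0,\,y=0\}$. Assume that $\rho^{1-s}w$ is locally bounded. Then $h$ is harmonic in the variables $(x',\rho)$, $\rho>0$, and
\[
|w-h\rho^{s-1}\Theta|\le C\|w\|_{L^2(B_1)}\,\rho^{1+s}\qquad\text{in }B_{1/2}.
\]
If $w$ is entire and $\|w\|_{0,R}=o(R^{1+s})$, then $w=h\rho^{s-1}\Theta$. If it is also locally bounded, it is a multiple of $U_+$.
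\end{lem}

\begin{proof}
In polar coordinates in the $(x_n,y)$ plane, the equation is
\[
w_{\rho\rho}+\frac{2-2s}\rho w_\rho+\Delta_{x'}w=\frac{Tw}{\rho^2},
\]
where $T$ is a Sturm--Liouville operator on the upper half circle. The solutions $U_+$ and $(x_n-s\rho)U_+$ have zero and one sign changes there. So the first two eigenvalues of $T$ are $s(1-s)$ and $(1+s)(2-s)$. Projecting onto $\Theta$ gives $\Delta h=0$.

Let $\mu(x',\rho)$ be the angular $L^2$ norm of $w-h\rho^{s-1}\Theta$. Then
\[
\mu_{\rho\rho}+\frac{2-2s}\rho\mu_\rho+\Delta_{x'}\mu\ge\frac{(1+s)(2-s)}{\rho^2}\mu .
\]
This says that $\rho^{-1-s}\mu$ is subharmonic in $\R^{n-1}\times(\R^5\setminus\{0\})$, with $\rho$ the radius in $\R^5$. It is $O(\rho^{-2})$, so the singularity is removable. The mean value inequality bounds it by $C\|w\|_{L^2}$, and local estimates give the pointwise bound.

The statement on entire solutions follows by scaling. If $w$ is locally bounded, then $h$ vanishes on $\{\rho=0\}$ and grows less than quadratically, so $h=c\rho$.
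\end{proof}

The second lemma is a form of the Knaster--Kuratowski--Mazurkiewicz theorem.

\begin{lem}\label{top}
Let $C_1,\dots,C_{m+1}\subset\R^m$ be the cones over the facets of a regular simplex centered at $0$. Let closed sets $F_1,\dots,F_k$ cover the closed unit ball. Assume that, on the unit sphere, $F_i$ lies in a sufficiently small neighborhood of $C_i$ for $i\le m+1$, and is empty for $i>m+1$. Then some point belongs to $m+1$ of the sets.
\end{lem}

\begin{proof}
Otherwise, a partition of unity subordinate to slightly larger open sets maps the ball into the $(m-1)$-skeleton of a simplex with $k$ vertices. It maps the sphere, with degree $\pm1$, onto the boundary of the face spanned by the first $m+1$ vertices. This cycle does not bound in the skeleton, a contradiction.
\end{proof}

\end{document}
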